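\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.3cm]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Nonnegative solutions of the fractional porous medium equation]{Martin representation of nonnegative solutions of the fractional porous medium equation in bounded open sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

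\begin{abstract}
We classify all nonnegative distributional solutions of $\partial_tu+(-\Delta)^{\alpha/2}u^m=0$, where $m>1$ and $0<\alpha<2$, in a cylinder over an arbitrary bounded open set. A solution is uniquely determined by its exterior values, a lateral measure on the Martin boundary, and an initial trace, which is either a measure or identically infinite. Conversely, all data satisfying an explicit integrability condition occur. In particular, we obtain the fractional version of the Dahlberg--Kenig theorem on the initial-Dirichlet problem. In Lipschitz sets, convergence of solutions with finite initial trace and zero exterior values is equivalent to vague convergence of their data. The results also hold for the classical porous medium equation in every bounded domain.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix $d\ge2$, $m>1$, and $0<\alpha\le2$, and write $L:=(-\Delta)^{\alpha/2}$. Thus, for $\alpha<2$,
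\[
L\zeta(x)=\mathrm{p.v.}\int_{\Rd}(\zeta(x)-\zeta(y))\,\nu(x-y)\,dy,\qquad \nu(y):=c_{d,\alpha}|y|^{-d-\alpha},
\]
while for $\alpha=2$ we have $L=-\Delta$ and put $\nu:=0$. We call a subset of $\Rd$ \emph{admissible} if it is nonempty, open, bounded and, when $\alpha=2$, connected. Let $D$ be admissible and $0<T\le\infty$. The purpose of this paper is to describe all nonnegative solutions of the porous medium equation
\begin{equation}\label{eq:PME}
\partial_tu+L(u^m)=0\quad\text{in }(0,T)\times D.
\end{equation}
We impose no condition at $t=0$ or on $\partial D$, and we only assume the integrability needed to write the equation. Let $\cL(D):=L^1(\Rd,(1+|x|)^{-d-\alpha}dx)$ if $\alpha<2$, and $\cL(D):=L^1_{\rm loc}(D)$ if $\alpha=2$. By a \emph{solution} of \eqref{eq:PME} we mean a function $u\ge0$ on $(0,T)\times\Rd$, equal to zero off $D$ if $\alpha=2$, such that $\int_s^tu(r)^m\,dr\in\cL(D)$ for $0<s<t<T$ and
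\[
\int_0^T\!\!\int_{\Rd}\big(u\,\partial_t\zeta-u^mL\zeta\big)\,dx\,dt=0,\qquad \zeta\in C_c^\infty((0,T)\times D).
\]

A description of all nonnegative solutions by their traces is known as a Widder theory. For the classical porous medium equation in $\Rd$ it is due to Aronson and Caffarelli \cite{AC}, B\'enilan, Crandall, and Pierre \cite{BCP}, and Dahlberg and Kenig \cite{DK84}. In \cite{DK88}, Dahlberg and Kenig treated the solutions which vanish on the lateral boundary of a smooth bounded cylinder. One of them, the \emph{friendly giant}, has infinite initial values. Each of the others is determined by a measure in $D$ and a measure on the corner $\{0\}\times\partial D$. Nonzero lateral traces were studied by Chou and Kwong \cite{CK}, and we claim no novelty when $\alpha=2$ and $D$ is smooth.

Much less is known for $\alpha<2$. In $\Rd$, Grillo, Muratori, and Punzo \cite{GMP} proved existence and uniqueness for finite initial measures, and Ruiz-Cases \cite{RC} developed a Widder theory for fast diffusion. In smooth bounded domains with zero exterior values, Bonforte, Sire, and V\'azquez \cite{BSV} solved the problem for data in the dual energy space. Bonforte and V\'azquez \cite{BV15,BV16} constructed minimal weak dual solutions for initial functions integrable against the first eigenfunction; see \cite{BFR} and the recent paper of Huo, Jin, and Xiong \cite{HJX} for their regularity. Solutions generated by singular boundary data have been described for the linear equation, $m=1$, by Chan, G\'omez-Castro, and V\'azquez \cite{CGV} in regular domains and by Armstrong, Bogdan, and Rutkowski \cite{ABR} in Lipschitz sets. To our knowledge, for $m>1$ and $\alpha<2$ the classification was not known even for solutions in a ball which vanish continuously at the boundary. We give it for every admissible set.

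Let $G$ denote the Green function and the Green operator of $L$ in $D$, and let
\[
P_D(x,z):=\int_DG(x,y)\nu(y-z)\,dy,\qquad x\in D,\ z\in D^c,
\]
be the Poisson kernel. We fix $0\le\psi\in C_c^\infty(D)$ with $\int\psi=1$ and put $\Phi:=G\psi$. If $D$ is $C^{1,1}$, then $\Phi$ is comparable to $\operatorname{dist}(\cdot,D^c)^{\alpha/2}$. We denote by $\partial_MD$ the minimal Martin boundary and by
\[
M(x,Q):=\lim_{D\ni y\to Q}\frac{G(x,y)}{\Phi(y)},\qquad x\in D,\ Q\in\partial_MD,
\]
the Martin kernel, so that $\int M(x,Q)\psi(x)\,dx=1$. For $\alpha<2$, the set $\partial_MD$ consists of the accessible points of $\partial D$, see \cite{BKK}. For Lipschitz $D$ and all $\alpha$ we have $\partial_MD=\partial D$.

Given a function $g\ge0$ on $(0,T)\times D^c$ (with $g=0$ if $\alpha=2$), a measure $\mu(dr\,dQ)$, and a time interval $J$, we let
\begin{equation}\label{eq:Lambda}
\Lambda_J(x):=\int_{J\times\partial_MD}M(x,Q)\,\mu(dr\,dQ)+\int_J\int_{D^c}P_D(x,z)\,g(r,z)^m\,dz\,dr,\qquad x\in D.
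\end{equation}
We say that $(\mu,g)$ is \emph{locally finite} on an interval if $\int\Lambda_J\psi<\infty$ for each compact subinterval $J$. Finally, let $\theta(t):=t^{-1/(m-1)}$, and let $W$ be the bounded positive solution of $(m-1)W^m=GW$ constructed in Lemma~\ref{lem:W}. The friendly giant is the solution $\theta(t)W(x)$.

\begin{theorem}\label{th:main}
Let $D$ be admissible, let $u$ be a solution of \eqref{eq:PME}, and let $g$ be the restriction of $u$ to $(0,T)\times D^c$. Then exactly one of the following holds.
\begin{enumerate}
\item[(I)] There are a measure $\mu_0$ on $D$ and a measure $\mu$ on $[0,T)\times\partial_MD$ such that $\int\Phi\,d\mu_0<\infty$, the pair $(\mu,g)$ is locally finite on $[0,T)$, and for almost every $t\in(0,T)$,
\begin{equation}\label{eq:I}
Gu(t)+\int_0^tu(r)^m\,dr=G\mu_0+\Lambda_{[0,t]}\quad\text{in }D.
\end{equation}
\item[(II)] We have $u\ge\theta W$, and there is a measure $\mu$ on $(0,T)\times\partial_MD$ such that $(\mu,g)$ is locally finite on $(0,T)$ and, for all $s<t$ in a subset of $(0,T)$ of full measure,
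\begin{equation}\label{eq:II}
\int_Du(s)\Phi<\infty\quad\text{and}\quad Gu(t)+\int_s^tu(r)^m\,dr=Gu(s)+\Lambda_{(s,t]}\quad\text{in }D.
\end{equation}
\end{enumerate}
In both cases the measures are determined by $u$. Conversely, every triple $(\mu_0,\mu,g)$ with the integrability stated in {\rm(I)} corresponds to exactly one solution of type {\rm(I)}, and every pair $(\mu,g)$ locally finite on $(0,T)$ corresponds to exactly one solution of type {\rm(II)}.
\end{theorem}

In Lipschitz sets the correspondence is continuous in both directions. For a solution of type (I), we call $\sigma:=\delta_0\otimes(\Phi\mu_0)+\mu$ its \emph{trace}. This is a Radon measure on $[0,T)\times\overline D$.

\begin{theorem}\label{th:Lip}
Let $D$ be admissible and Lipschitz. Let $u,u_1,u_2,\ldots$ be solutions of type {\rm(I)} vanishing off $D$, with traces $\sigma,\sigma_1,\sigma_2,\ldots$.
\begin{enumerate}
\item[(a)] As $t\to0^+$ in a set of full measure, $\Phi u(t)\,dx$ converges weakly on $\overline D$ to $\sigma(\{0\}\times\cdot\,)$.
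\item[(b)] We have $\sigma_n\to\sigma$ vaguely on $[0,T)\times\overline D$ if and only if $u_n\to u$ in $L^m((0,t)\times K)$ for all $t<T$ and all compact $K\subset D$.
\end{enumerate}
\end{theorem}

The next statement extends the theorem of \cite{DK88}, for power nonlinearities, to all $\alpha$ and to Lipschitz sets.

\begin{corollary}\label{cor:DK}
Let $D$ be admissible and Lipschitz, and let $u$ be a solution vanishing off $D$. The following are equivalent:
\begin{enumerate}
\item[(i)] a version of $u$ tends to $0$ at $\partial D$, locally uniformly in $t\in(0,T)$;
\item[(ii)] $\mu((0,T)\times\partial D)=0$;
\item[(iii)] $u\le\theta W$.
\end{enumerate}
The map $u\mapsto\lim_{t\to0^+}\Phi u(t)\,dx$ is a bijection from the set of such solutions other than $\theta W$ onto the set of finite measures on $\overline D$.
\end{corollary}

Let us point out some consequences. The lateral measure may be singular in both time and space. For instance, $\mu=\delta_{(0,Q)}$ produces a nontrivial solution which vanishes at the lateral boundary and tends to zero in $L^1_{\rm loc}(D)$ as $t\to0^+$. In (II), the data may grow arbitrarily fast as $t\to0^+$. If $\int\Lambda_{(0,t]}\psi=\infty$, then only type (II) is possible, so $(\mu,g)$ determines the solution with no initial condition at all.

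We now outline the proofs. Following Pierre \cite{P} and \cite{DK88,BV15}, we work with Green potentials of solutions. This lets us read the parabolic boundary data from the elliptic Martin representation. The main step is a comparison principle for the potentials, which need not be bounded and may jump in time. Two devices replace regularity. First, we delay one of the two solutions. After a correction, their difference is then dominated at all times by a single Green potential, which allows us to work away from $\partial D$. Second, we prove a maximum principle by differentiating the energy of an obstacle problem. Existence follows from time discretization and a weighted truncation estimate. The same estimate shows that every solution which is not of type (I) lies above the friendly giant. Above it, the equation is contractive enough to erase the initial condition.

Section~\ref{sec:prelim} collects the linear theory. The comparison principle is proved in Section~\ref{sec:comp}, and existence and stability in Section~\ref{sec:exist}. Section~\ref{sec:inf} deals with infinite initial values. The results stated above are proved in Section~\ref{sec:repr}, and an elliptic lemma is deferred to Appendix~\ref{app}.

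\section{Preliminaries}\label{sec:prelim}

All functions and measures are Borel, and measures are nonnegative. We identify functions which agree almost everywhere (a.e.), and inequalities between functions are meant a.e. The letter $K$ stands for a compact subset of $D$. Constants $c,C\in(0,\infty)$ may depend on $d,\alpha,m,D,\psi$ and on the indicated parameters. We usually omit $dx$ and $dt$ in integrals.

\subsection{Potential theory}
Let $O$ be admissible. We write $P^O_t$ for the symmetric sub-Markov semigroup of $-L$ with the zero condition outside $O$, and $G_O=\int_0^\infty P_t^O\,dt$. For $y\in\cL(O)$, the distribution $Ly$ in $O$ is given by $\zeta\mapsto\int yL\zeta$. The cone of superharmonic functions is
\[
\cS(O):=\{e\in\cL(O):\ e\ge0,\ \ e=0\text{ off }O,\ \ Le\ge0\text{ in }O\}.
\]
We drop $O$ from the notation when $O=D$, and for $e\in\cS$ we put $\|e\|:=\int e\psi$. Thus $\|Gf\|=\int f\Phi$. We use the following standard facts.

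\begin{enumerate}
\item[(P1)] The Green function $G_O$ is bounded below by a positive constant on compact subsets of $O\times O$. For bounded $f$, the function $G_Of$ is bounded and continuous in $O$. If $O_n\uparrow O$, then $G_{O_n}\uparrow G_O$. If $\eta$ is a measure on $O$ and $G_O\eta\not\equiv\infty$ in $O$, then $G_O\eta\in\cS(O)$ and $LG_O\eta=\eta$.
\item[(P2)] (Riesz--Martin representation.) Every $e\in\cS(O)$ equals $G_O(Le)+h$, where $h\in\cS(O)$ and $Lh=0$ in $O$. Such functions $h$ are exactly the Martin integrals of finite measures on $\partial_MO$, and $h$ determines the measure.
\item[(P3)] Every $e\in\cS(O)$ has an excessive version. Hence $P^O_te\in\cS(O)$ and $P_t^Oe\uparrow e$ as $t\downarrow0$, and $e$ is an increasing limit of potentials of bounded nonnegative functions. Moreover, the \emph{domination principle} holds: if $f\ge0$ is bounded and $G_Of\le e$ on $\{f>0\}$, then $G_Of\le e$ in $O$.
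\end{enumerate}

For $\alpha=2$, see \cite[Chapters 4 and 8]{AG}. For $\alpha<2$, see \cite{BB,BKK}. In that case, mollification and the maximum principle on smooth subsets of $O$ give $e\ge G_O(Le)$. The remainder is $\alpha$-harmonic by \cite[Section 3]{BB}, and its Martin representation in an arbitrary bounded open set is proved in \cite{BKK}. For (P3) we refer to \cite{BH}. By truncating the functions in (P3), we see that
\begin{equation}\label{eq:approx}
\text{every $e\in\cS$ is a limit in $L^1_{\rm loc}(D)$ of $Gf_n\le e$, with $f_n\ge0$ bounded and compactly supported in $D$.}
\end{equation}

We also need the weak Harnack inequality:
\begin{equation}\label{eq:Harnack}
\int_Ke\le C(K)\|e\|\qquad\text{and}\qquad e\ge c(K)\|e\|\ \text{ on }K,\qquad e\in\cS.
\end{equation}
By (P2), it suffices to check this for $e=M(\cdot,Q)$ and $e=G(\cdot,y)$. It follows from (P1) when $y$ lies in a fixed large compact set, and from the Harnack inequality otherwise. If $\alpha<2$, then $L\psi\le C\one_{\operatorname{supp}\psi}-c$ in $D$. Since $\int eL\psi\ge0$, we obtain
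\begin{equation}\label{eq:L1}
\int_De\le C\|e\|,\qquad e\in\cS,\ \alpha<2.
\end{equation}
Consequently, for all $\alpha$, the limit of a monotone sequence in $\cS$ with bounded norms belongs to $\cS$.

\subsection{Auxiliary results}

\begin{lemma}\label{lem:Riesz}
Let $O$ be admissible, $0\le y\in\cL(O)$, and $0\le f\in L^1_{\rm loc}(O)$. If $Ly\ge f$ in $O$, then $\one_Oy-G_Of\in\cS(O)$.
\end{lemma}
\begin{proof}
In $O$ we have
\begin{equation}\label{eq:cut}
L(\one_Oy)=Ly+\int_{O^c}y(z)\nu(\cdot-z)\,dz.
\end{equation}
So $\one_Oy\in\cS(O)$ and $L(\one_Oy)\ge f$. Now apply (P2) and (P1).
\end{proof}

\begin{lemma}\label{lem:lin}
{\rm(a)} For $\eps>0$ and $f\ge0$ we have $P_\eps f\le C(K,\eps)\int f\Phi$ on $K$.

{\rm(b)} There is a bounded function $\omega$ with $\omega(0+)=0$ such that
\[
\int_Be^{1/m}\,\Phi\le\omega(|B|)\,\|e\|^{1/m},\qquad e\in\cS,\ B\subset D.
\]
\end{lemma}
\begin{proof}
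Let $p_t$ be the kernel of $P_t$. Recall that $p_t\le Ct^{-d/\alpha}$ and $P_t1\le C\exp(-ct)$.

(a) We show that $p_\eps(x,y)\le C\Phi(y)$ for $x\in K$ and $y\in D$. If $\alpha<2$, then the semigroup property and \eqref{eq:L1} give $p_\eps(x,y)\le CP_{\eps/2}1(y)\le CG1(y)\le C\Phi(y)$. If $\alpha=2$, then the parabolic Harnack inequality gives $p_\eps(x,y)\le Cp_t(z,y)$ for $t\in[2\eps,3\eps]$ and $z\in\operatorname{supp}\psi$. We integrate this against $\psi(z)\,dz\,dt$.

(b) By H\"older's inequality and (P3), $P_t(\one_Be^{1/m})\le e^{1/m}(P_t\one_B)^{1-1/m}$. Therefore
\[
\int_Be^{1/m}\Phi=\int\psi\,G(\one_Be^{1/m})\le C\|e\|^{1/m}\int_0^\infty\big(\exp(-ct)\wedge t^{-d/\alpha}|B|\big)^{1-1/m}dt.\qedhere
\]
\end{proof}

The following construction is the usual monotone iteration for sublinear equations, cf.\ \cite{BK}.

\begin{lemma}\label{lem:W}
Let $c_0:=(\sup G1/(m-1))^{1/(m-1)}$. For every admissible $O\subset D$ there is $W_O$ such that $0<W_O\le c_0$ in $O$ and $(m-1)W_O^m=G_OW_O$. Furthermore, $W:=W_D$ satisfies $W^m\ge c\Phi$.
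\end{lemma}
\begin{proof}
The map $\mathcal Tf:=(Gf/(m-1))^{1/m}$ preserves order, and $\mathcal Tc_0\le c_0$. Since $m>1$, for small $\eps>0$ we have $\eps\psi\le c_0$ and $\mathcal T(\eps\psi)\ge\eps\psi$. Hence $\mathcal T^nc_0$ decreases to a fixed point $W\ge\eps\psi$, and $(m-1)W^m\ge\eps\Phi$. The same argument applies in $O$, because $G_O\le G$.
\end{proof}

\section{Comparison of Green potentials}\label{sec:comp}

The results of Sections~\ref{sec:comp}--\ref{sec:inf} hold for every admissible set, and later we also apply them to subsets of $D$.

\begin{definition}
A \emph{datum} is a map $F\colon(-\infty,T)\to\cS$ such that $F(t)=0$ for $t<0$ and $F(t)-F(s)\in\cS$ for $s<t$. A function $u\ge0$ on $(0,T)\times D$ is an \emph{$F$-solution} if
\[
Gu(t)+\int_0^tu(r)^m\,dr=F(t)\quad\text{for a.e. }t\in(0,T).
\]
\end{definition}

When specifying a datum, we only give its values for $t\ge0$. By \eqref{eq:Harnack}, a datum is continuous in $L^1_{\rm loc}(D)$ at all but countably many times. If $F$ has the stated properties only on a dense subset of $(0,T)$, we extend it by taking right limits.

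We begin with a maximum principle. The bound $\rho\le(a-b)^+$ in its proof is an inequality of Lewy--Stampacchia type.

\begin{lemma}\label{lem:max}
Let $O$ be admissible, $T<\infty$, and $k>0$. Let $a,b\ge0$ be functions on $(0,T)\times O$ such that $a\le k$ and $b^m$ is integrable. Suppose that $Z\colon[0,T)\to L^1(O)$ satisfies $Z(0)\le0$ and
\begin{enumerate}
\item[(i)] $G_O(a(t)-b(t))-Z(t)\in\cS(O)$ for a.e.\ $t$,
\item[(ii)] $Z(t)-Z(s)\le\int_s^t(b^m-a^m)\,dr$ for all $0\le s<t<T$.
\end{enumerate}
Then $Z(t)\le0$ for every $t$.
\end{lemma}
\begin{proof}
Let $q:=b^m-a^m$ and
\[
\cJ_t(f):=\int_OfZ(t)-\frac12\int_Of\,G_Of,\qquad E(t):=\sup\{\cJ_t(f):0\le f\le k\}.
\]
The functional $\cJ_t$ is concave and weak$^*$ upper semicontinuous on bounded subsets of $L^\infty(O)$. We have $0\le E<\infty$ and $E(0)=0$. By (ii), the function $E(t)-k\int_0^t\|q(r)\|_{L^1(O)}dr$ is nonincreasing. Thus $E$ is differentiable a.e.\ and $E(t)\le\int_0^tE'$. We will prove that $E'\le0$ a.e.

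Fix $t$ for which (i) holds, and put $f_0:=(a(t)-b(t))^+\le k$. Then $Z(t)=G_Of_0-e$ for some $e\in\cS(O)$. Let $\rho$ maximize $\cJ_t$ over the smaller set $\{0\le f\le f_0\}$. The first variation gives
\[
Z(t)\le G_O\rho\ \text{ on }\{\rho<f_0\},\qquad Z(t)\ge G_O\rho\ \text{ on }\{\rho>0\}.
\]
The first inequality says that $G_O(f_0-\rho)\le e$ on $\{f_0-\rho>0\}$. By the domination principle, it holds in all of $O$. Hence $Z(t)-G_O\rho$ is nonpositive and vanishes on $\{\rho>0\}$. By concavity, for every bounded $f\ge0$,
\[
\cJ_t(f)\le\cJ_t(\rho)+\int_O(f-\rho)(Z(t)-G_O\rho)\le\cJ_t(\rho).
\]
Therefore $E(t)=\cJ_t(\rho)$. Since $a(t)>b(t)$ on $\{\rho>0\}$, we have $\int\rho\,q(t)\le0$. So for $s<t$,
\[
E(t)-E(s)\le\cJ_t(\rho)-\cJ_s(\rho)\le\int_s^t\!\!\int_O\rho\,q(r)\,dx\,dr\le k\int_s^t\|q(r)-q(t)\|_{L^1(O)}\,dr.
\]
The right-hand side is $o(t-s)$ if $t$ is a Lebesgue point of $q\colon(0,T)\to L^1(O)$. Thus $E'\le0$ a.e., and so $E\equiv0$. Taking $f=\eps\one_{\{Z(t)>0\}}$ and letting $\eps\to0^+$, we get $Z(t)\le0$.
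\end{proof}

In the next proof, smoothing and Jensen's inequality turn a solution into a subsolution of the equation for potentials. This idea is taken from \cite{DK93}.

\begin{theorem}\label{th:comp}
For $i=1,2$, let $F_i$ be a datum and $u_i$ an $F_i$-solution. If $F_2-F_1$ is nondecreasing in $t\in(-\infty,T)$, then $Gu_1(t)\le Gu_2(t)$ for a.e.\ $t$. In particular, for every datum $F$ there is at most one $F$-solution.
\end{theorem}
\begin{proof}
After decreasing $T$, we may assume that $T<\infty$ and that $F_i(T)$ are defined. Put $u_i(t)=0$ for $t<0$ and $w_i(t):=\int_{-\infty}^tu_i^m\,dr$. Then $Gu_i=F_i-w_i$, $i=1,2$, at all times in a set $I\subset(-\infty,T)$ of full measure. Fix $\eps,\delta>0$, and for $t\in[0,T)$ define
\[
Z(t):=w_2(t-\delta)-P_\eps w_1(t)-(F_2-P_\eps F_1)(t-\delta),\qquad a(t):=P_\eps u_1(t),\qquad b(t):=u_2(t-\delta).
\]

\emph{Step 1: increments in time.} We have $Z(0)=0$. The function $F_2-P_\eps F_1=(F_2-F_1)+(F_1-P_\eps F_1)$ is nondecreasing in time, because $P_\eps e\le e$ for every increment $e$ of $F_1$. By Jensen's inequality, $P_\eps(u_1^m)\ge a^m$. Hence
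\begin{equation}\label{eq:Zt}
Z(t)-Z(s)\le\int_s^t(b^m-a^m)\,dr,\qquad 0\le s<t<T.
\end{equation}

\emph{Step 2: a majorant independent of time.} Let $t$ and $t-\delta$ belong to $I$. Since $P_\eps$ commutes with $G$,
\begin{equation}\label{eq:Zx}
Z(t)=Ga(t)-Gb(t)-P_\eps\big(F_1(t)-F_1(t-\delta)\big),\qquad\text{so}\qquad LZ(t)\le a(t)-b(t)\ \text{ in }D.
\end{equation}
Furthermore, $w_2\le F_2$. Therefore, for every $r\in I\cap[t-\delta,t]$,
\[
Z(t)\le P_\eps\big(F_1(t-\delta)-w_1(t)\big)\le P_\eps\big(F_1(r)-w_1(r)\big)=P_\eps Gu_1(r)\le Gu_1(r).
\]
Choose a finite set $I_0\subset I$ which meets $[t-\delta,t]$ for every $t\in(0,T)$, and let $f:=\sum_{r\in I_0}u_1(r)$. Then $Gf\in\cS$ and $Z(t)\le Gf$ for a.e.\ $t$.

\emph{Step 3: localization.} Let $O\Subset D$ be admissible. Since $\int u_1(t)\Phi\le\|F_1(T)\|$ for a.e.\ $t$, Lemma~\ref{lem:lin}(a) shows that $a$ is bounded on $(0,T)\times O$. For a.e.\ $t$, the function $y:=Gf-Z(t)+G_Oa(t)$ is nonnegative on $\Rd$, and $Ly\ge f+b(t)$ in $O$ by \eqref{eq:Zx}. Let
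\[
\widetilde Z(t):=\one_O\big(Z(t)-Gf+G_Of\big).
\]
By Lemma~\ref{lem:Riesz},
\[
G_O(a(t)-b(t))-\widetilde Z(t)=\one_Oy-G_O(f+b(t))\in\cS(O).
\]
Also, $\widetilde Z(0)\le0$, and $\widetilde Z$ satisfies \eqref{eq:Zt} in $O$. Lemma~\ref{lem:max} yields $Z(t)\le Gf-G_Of$ in $O$. Letting $O\uparrow D$, we obtain $Z(t)\le0$.

We now let $\eps\to0^+$ and find that
\[
w_2(t-\delta)-w_1(t)\le(F_2-F_1)(t-\delta)\le(F_2-F_1)(t).
\]
As $\delta\to0^+$, this becomes $Gu_1(t)\le Gu_2(t)$ for $t\in I$. Uniqueness follows, because $LGu_i(t)=u_i(t)$.
\end{proof}

\section{Existence and stability}\label{sec:exist}

\subsection{Truncation estimates}
We use truncations in the spirit of Boccardo and Gallou\"et \cite{BG}, with the weight $\Phi$. Fix a smooth probability density $\chi$ supported in the unit ball, and let $\chi_r:=r^{-d}\chi(\cdot/r)$. For $0<r\le r_K:=\frac12\operatorname{dist}(K,D^c)$, put
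\[
\Gamma_{K,r}(z):=\int_K\int_{\Rd}|z(x)-z(x-y)|^2\chi_r(y)\,dy\,dx.
\]
For $k>0$, let $\Psi_k(a):=\int_0^a(b^m\wedge k)\,db$. The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:res}
For every $\tau>0$ there is an order-preserving map $R_\tau$ of $\{f\in L^2(D):f\ge0\}$ into itself such that $u=R_\tau f$ satisfies $Gu+\tau u^m=Gf$ and
\[
\tau\,\Gamma_{K,r}(u^m\wedge k)\le C_K\,r^\alpha\int_D\big(\Psi_k(f)-\Psi_k(u)\big)\Phi,\qquad k>0,\ 0<r\le r_K.
\]
The constant $C_K$ does not depend on $\tau,f,k,r$.
\end{lemma}

With these constants, we say that $u\ge0$ satisfies $(E_A)$ on $(0,T)$ if
\[
\int_0^T\Gamma_{K,r}(u(t)^m\wedge k)\,dt\le C_K\,A\,k\,r^\alpha\qquad\text{for all $K$, $k>0$, and $0<r\le r_K$}.
\]
It will be important that the next bound is linear in $A$.

\begin{lemma}\label{lem:high}
Let $\gamma:=\alpha/(md)$. If $u$ satisfies $(E_A)$ on $(0,T)$ and $\int u(t)\Phi\le N$ for a.e.\ $t$, then
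\[
\int_0^T\!\!\int_K(u^m-k)^+\le CAk^{-\gamma},\qquad k\ge C,
\]
where $C=C(K,N)$ does not depend on $A$ or $T$.
\end{lemma}
\begin{proof}
Let $z:=u^m\wedge k\le k^{1-1/m}u$. Since $\Phi$ is bounded below on the $r_K$-neighborhood of $K$, for $r\le r_K$ we have $\chi_r*z(t)\le C_1r^{-d}k^{1-1/m}$ on $K$, with $C_1=C_1(K,N)$. Define $r$ by $r^d=2C_1k^{-1/m}$; then $r\le r_K$ for large $k$. On the set $B_k:=\{(t,x)\in(0,T)\times K:u^m\ge k\}$ we have $z-\chi_r*z\ge k/2$. By Jensen's inequality and $(E_A)$, it follows that $(k/2)^2|B_k|\le C_KAkr^\alpha$. Thus $|B_k|\le CAk^{-1-\gamma}$, and we integrate in $k$.
\end{proof}

\begin{lemma}\label{lem:compact}
Let $T,A<\infty$, and let $u_n\ge0$ satisfy $(E_A)$ on $(0,T)$. Suppose that $Gu_n(t)=F_n(t)-w_n(t)$ for a.e.\ $t$, where $F_n$ and $w_n$ are nonnegative and nondecreasing in $t$. Suppose also that $F_n(t)$, $w_n(t)$, and $\int_0^Tu_n^m\,dr$ are bounded above by a function $e_n\in\cS$ with $\|e_n\|\le A$. Then, along a subsequence, there is $u$ such that
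\begin{equation}\label{eq:conv}
u_n\to u\ \text{ in }L^m((0,T)\times K)\text{ for every }K,\qquad\text{and}\qquad\int_0^T\!\!\int_D|u_n-u|\,\Phi\to0.
\end{equation}
Moreover, $Gu_n\to Gu$ in $L^1((0,T)\times K)$ for every $K$, and $u$ satisfies $(E_A)$.
\end{lemma}
\begin{proof}
We have $\int u_n(t)\Phi\le A$ for a.e.\ $t$. Let $\zeta\in C_c^\infty(D)$. For a.e.\ $t$,
\[
\int u_n(t)\zeta=\int(F_n(t)-w_n(t))L\zeta.
\]
The supremum and the variation in $t$ of the right-hand side are at most $2\int e_n|L\zeta|$, which is bounded in $n$ by \eqref{eq:Harnack} and \eqref{eq:L1}. By Helly's theorem, a diagonal argument, and density, we may assume that for a.e.\ $t$ the integrals $\int u_n(t)\zeta$ converge for all $\zeta\in C_c(D)$. By bounded convergence, $\chi_r*u_n$ then converges in $L^1((0,T)\times K)$ for every $r\le r_K$.

Write $u_n=(u_n^m\wedge k)^{1/m}+(u_n-k^{1/m})^+$. The second term is at most $k^{1/m-1}u_n^m$. For the first, we use $|a^{1/m}-b^{1/m}|\le|a-b|^{1/m}$, H\"older's inequality, and $(E_A)$. This gives
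\[
\|u_n-\chi_r*u_n\|_{L^1((0,T)\times K)}\le C(K,A,T)\big((kr^\alpha)^{1/(2m)}+k^{1/m-1}\big).
\]
Taking $k$ large and then $r$ small, we see that $(u_n)$ is a Cauchy sequence in $L^1((0,T)\times K)$. So we may assume that $u_n\to u$ a.e. By Lemma~\ref{lem:high}, the functions $u_n^m$ are uniformly integrable on $(0,T)\times K$, which yields the first part of \eqref{eq:conv}.

By H\"older's inequality, $\int_0^Tu_n\,dt\le T^{1-1/m}e_n^{1/m}$. Hence, by Lemma~\ref{lem:lin}(b),
\[
\int_0^T\!\!\int_{D\setminus K}u_n\Phi\le T^{1-1/m}A^{1/m}\,\omega(|D\setminus K|).
\]
This proves the second part of \eqref{eq:conv}. The potentials converge because $G\one_K\le C(K)\Phi$ by \eqref{eq:Harnack}. Finally, $(E_A)$ passes to the limit by Fatou's lemma.
\end{proof}

\subsection{Construction of solutions}

\begin{theorem}\label{th:exist}
For every datum $F$ there is exactly one $F$-solution $u_F$. Furthermore:
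\begin{enumerate}
\item[(a)] For $t<T$, the function $u_F$ satisfies $(E_A)$ on $(0,t)$ with $A=\|F(t)\|$.
\item[(b)] If $F$ and $F'$ are data, then $u_F\le u_{F+F'}$.
\item[(c)] Let $F_n$ be data such that $\sup_n\|F_n(t)\|<\infty$ for every $t<T$, and $F_n(t)\to F(t)$ as distributions in $D$ for a.e.\ $t$. Then $u_{F_n}\to u_F$ in the sense of \eqref{eq:conv} on $(0,t)$, for every $t<T$.
\end{enumerate}
\end{theorem}
\begin{proof}
By the uniqueness in Theorem~\ref{th:comp}, we may assume that $T<\infty$ and that $F(T)$ is defined. Let $K_n$ be compact sets whose interiors increase to $D$. Given $n$, let $\tau=T/n$, $t_j=j\tau$, $h_1=F(t_1)$, and $h_j=F(t_j)-F(t_{j-1})$ for $2\le j\le n$. By \eqref{eq:approx}, there are bounded $f_j\ge0$ with $Gf_j\le h_j$ and $\int_{K_n}(h_j-Gf_j)\le n^{-2}$. Put $v_0=0$ and $v_j=R_\tau(v_{j-1}+f_j)$. For $t\in(t_{j-1},t_j]$, define
\[
u_n(t):=v_j,\qquad F_n(t):=\sum_{i\le j}Gf_i,\qquad w_n(t):=\int_0^{t_j}u_n^m\,dr.
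\]
By Lemma~\ref{lem:res}, $Gu_n=F_n-w_n$, and so $w_n\le F_n\le F(T)$. We have $\Psi_k(v_{j-1}+f_j)\le\Psi_k(v_{j-1})+kf_j$ and $\sum_j\int f_j\Phi\le\|F(T)\|$. Summing the estimate of Lemma~\ref{lem:res} over $j$, we see that $u_n$ satisfies $(E_A)$ with $A=\|F(T)\|$.

Let $u$ be a limit given by Lemma~\ref{lem:compact}. In $L^1_{\rm loc}(D)$ we have $w_n(t)\to\int_0^tu^m\,dr$ for every $t$, and $F_n(t)\to F(t)$ at every continuity point $t>0$ of $F$. Thus $u$ is an $F$-solution, and (a) holds.

To prove (b), choose $f_j$ for $F$ and $f_j'$ for $F'$, and run the construction for $F+F'$ with $f_j+f_j'$. The approximations are ordered because $R_\tau$ preserves order, so their limits are ordered too.

In the setting of (c), Lemma~\ref{lem:compact} applies to $u_{F_n}$ by (a). Every limit point is an $F$-solution, hence equals $u_F$.
\end{proof}

\section{Solutions with infinite initial values}\label{sec:inf}

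\subsection{The friendly giant}
For $e\in\cS$, let $v_e$ be the solution for the datum equal to $e$ on $[0,\infty)$. Since $(m-1)\theta'=-\theta^m$ and $(m-1)W^m=GW$,
\begin{equation}\label{eq:giant}
v_e(t)=\theta(t+s)W\qquad\text{if }e=\theta(s)GW,\ s>0.
\end{equation}

\begin{lemma}\label{lem:giant}
{\rm(a)} For every $e\in\cS$ we have $v_e\le\theta W$.

{\rm(b)} If $e_n\in\cS$ and $\|e_n\|\to\infty$, then $\int_a^b\int_D(\theta W-v_{e_n})\Phi\to0$ for all $0<a<b<\infty$.
\end{lemma}
\begin{proof}
(a) If $f\ge0$ is bounded and compactly supported in $D$, then $f\le\theta(s)W$ for small $s$. By Theorem~\ref{th:exist}(b) and \eqref{eq:giant}, $v_{Gf}\le\theta W$. The general case follows from \eqref{eq:approx} and Theorem~\ref{th:exist}(c).

(b) Let $f=\theta(s)W\one_K$. By \eqref{eq:Harnack}, for large $n$ we have $e_n\ge Gf$ on $K$, hence in $D$ by the domination principle. Theorem~\ref{th:comp} gives $Gv_{e_n}\ge Gv_{Gf}$. Integrating against $\psi$, we get
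\[
\liminf_{n\to\infty}\int_a^b\!\!\int_Dv_{e_n}\Phi\ge\int_a^b\!\!\int_Dv_{Gf}\Phi.
\]
We let $K\uparrow D$, using Theorem~\ref{th:exist}(c) and \eqref{eq:giant}, and then let $s\to0^+$. The right-hand side tends to $\int_a^b\int_D\theta W\Phi$. Together with (a), this proves (b).
\end{proof}

For the rest of this section, fix a pair $(\mu,g)$ which is locally finite on $(0,T)$. By (P1) and (P2), $\Lambda_{(s,t]}\in\cS$ for $0<s\le t<T$. For $0<s<T$ and $f\ge0$ with $\int f\Phi<\infty$, let $u^{s,f}$ be the unique nonnegative function $u$ on $(s,T)\times D$ such that
\[
Gu(t)+\int_s^tu^m\,dr=Gf+\Lambda_{(s,t]}\quad\text{for a.e. }t\in(s,T).
\]
It is given by Theorem~\ref{th:exist} after a shift of time. We say that $u\ge0$ on $(0,T)\times D$ is \emph{driven by $\Lambda$} if \eqref{eq:II} holds for all $s<t$ in a set $I\subset(0,T)$ of full measure. In that case $u=u^{s,u(s)}$ on $(s,T)$ for every $s\in I$.

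The following alternative is reminiscent of the dichotomy for supersolutions of the classical equation in \cite{KLLP}.

\begin{proposition}\label{prop:dich}
Let $u$ be driven by $\Lambda$. Then either $u\ge\theta W$, or there is $e\in\cS$ such that for a.e.\ $t$ we have $\Lambda_{(0,t]}\in\cS$ and
\[
Gu(t)+\int_0^tu^m\,dr=e+\Lambda_{(0,t]}.
\]
\end{proposition}
\begin{proof}
Suppose first that $\int u(s_n)\Phi\to\infty$ for some $s_n\in I$ tending to $0$. Let $e_n=Gu(s_n)$. By Theorem~\ref{th:exist}(b), $u(s_n+\cdot)\ge v_{e_n}$. In $L^1_{\rm loc}((0,T)\times D)$, the left-hand side tends to $u$, and the right-hand side tends to $\theta W$ by Lemma~\ref{lem:giant}. So $u\ge\theta W$.

Otherwise, there are $t_1\in I$ and $N<\infty$ such that $\int u(s)\Phi\le N$ for $s\in I\cap(0,t_1]$. For such $s<t_1$, let
\[
A_s:=\|Gu(s)+\Lambda_{(s,t_1]}\|=\int u(t_1)\Phi+\int_s^{t_1}\!\!\int u^m\psi<\infty.
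\]
By Theorem~\ref{th:exist}(a), $u$ satisfies $(E_{A_s})$ on $(s,t_1)$. Lemma~\ref{lem:high} with $K=\operatorname{supp}\psi$ gives
\[
A_s\le N+kt_1+CA_sk^{-\gamma},\qquad k\ge C,
\]
with $C$ independent of $s$. Choosing $k$ with $Ck^{-\gamma}\le1/2$, we see that $A_s$ is bounded as $s\to0^+$.

It follows that for $t\in I$, the function $F(t):=Gu(t)+\int_0^tu^m\,dr$ belongs to $\cS$. Indeed, it is the increasing limit, as $I\ni s\downarrow0$, of the functions $Gu(s)+\Lambda_{(s,t]}\in\cS$, whose norms are bounded. Moreover, $F(t)-F(s)=\Lambda_{(s,t]}$ for $s<t$ in $I$. We take for $e$ the decreasing limit of $F(s)$ as $I\ni s\downarrow0$.
\end{proof}

\subsection{Solutions above the friendly giant}
The bound in the next lemma depends neither on the initial values nor on $\Lambda$, and it vanishes as $s\to0^+$.

\begin{lemma}\label{lem:contr}
Let $0<s<T$, $f,f'\ge\theta(s)W$, and $\int(f+f')\Phi<\infty$. Then, for a.e.\ $t\in(s,T)$,
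\[
\int_D|u^{s,f}(t)-u^{s,f'}(t)|\,W^m\le2\kappa\,\big(\theta(t-s)-\theta(t)\big),\qquad\text{where }\kappa:=\int_DW^{m+1}.
\]
\end{lemma}
\begin{proof}
Let $u=u^{s,f}$ and $v=u^{s,f+b}$, where $b\ge0$ is bounded. By Theorem~\ref{th:exist}(b) and \eqref{eq:giant}, $v\ge u\ge\theta W$. For a.e.\ $t$ we have $G(v-u)(t)+\int_s^t(v^m-u^m)\,dr=Gb$. Integrating against $W$, we get
\[
(m-1)\int_D(v-u)(t)\,W^m+\int_s^t\!\!\int_D(v^m-u^m)W=\int_DW\,Gb<\infty.
\]
So $y(t):=\theta(t)+\kappa^{-1}\int_D(v-u)(t)W^m$ has an absolutely continuous version, and
\[
(m-1)y'=-\theta^m-\kappa^{-1}\int_D(v^m-u^m)W.
\]
Since $u\ge\theta W$, convexity gives $v^m-u^m\ge(\theta W+v-u)^m-\theta^mW^m$. By Jensen's inequality for the probability measure $\kappa^{-1}W^{m+1}dx$,
\[
(m-1)y'\le-\kappa^{-1}\int_D\Big(\theta+\frac{v-u}W\Big)^mW^{m+1}\le-y^m.
\]
Hence $(y^{1-m})'\ge1$, and so $y(t)\le\theta(t-s)$. We take $b=f'\wedge n$ and let $n\to\infty$. By Theorem~\ref{th:exist}(b),(c) and monotone convergence,
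\[
\int_D\big(u^{s,f+f'}(t)-u^{s,f}(t)\big)W^m\le\kappa\,\big(\theta(t-s)-\theta(t)\big),
\]
where the integrand is nonnegative. We exchange $f$ and $f'$ and add the two estimates.
\end{proof}

\begin{proposition}\label{prop:inf}
There is exactly one function $u\ge\theta W$ driven by $\Lambda$.
\end{proposition}
\begin{proof}
If $u$ and $u'$ are two such functions, then for a.e.\ $s$ Lemma~\ref{lem:contr} applies with $f=u(s)$ and $f'=u'(s)$. Letting $s\to0^+$ along a sequence, we get $u=u'$.

To prove existence, let $s_n\downarrow0$. Put $u_n=\theta W$ on $(0,s_n]$ and $u_n=u^{s_n,\theta(s_n)W}$ on $(s_n,T)$. As above, $u_n\ge\theta W$. Viewed from the initial time $s_{n+1}$, the function $u_n$ is the solution for the datum $\theta(s_{n+1})GW+\Lambda_{(s_n,t\vee s_n]}$, by \eqref{eq:giant}. The datum of $u_{n+1}$ is obtained by adding $\Lambda_{(s_{n+1},t\wedge s_n]}$. Hence $u_n\le u_{n+1}$. Let $u:=\lim_nu_n$.

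Fix $j$. For a.e.\ $s>s_j$, we may apply Lemma~\ref{lem:contr} to $u_n(s)$ and $u_j(s)$, for all $n\ge j$. Since $W^m\ge c\Phi$, it shows that $\int(u_n-u_j)(t)\Phi$ is bounded in $n$ for a.e.\ $t>s$. As $j$ is arbitrary, $\int u(t)\Phi<\infty$ for a.e.\ $t\in(0,T)$. Each $u_n$ satisfies \eqref{eq:II} on $(s_n,T)$, so $u$ is driven by $\Lambda$ by monotone convergence.
\end{proof}

\section{Representation of nonnegative solutions}\label{sec:repr}

\subsection{Arbitrary admissible sets}
It remains to pass from \eqref{eq:PME} to the identity \eqref{eq:II}.

\begin{lemma}\label{lem:trace}
Let $u$ be a solution of \eqref{eq:PME} with exterior values $g$. Then, for a.e.\ $s$ and all $t\in(s,T)$,
\begin{equation}\label{eq:AC}
Gu(s)\le\int_s^tu^m\,dr+C\theta(t-s)\quad\text{in }D,
\end{equation}
with $C$ independent of $u$. There is a unique measure $\mu$ on $(0,T)\times\partial_MD$ such that $(\mu,g)$ is locally finite on $(0,T)$ and $u|_{(0,T)\times D}$ is driven by $\Lambda$. Conversely, if $(\mu,g)$ is locally finite on $(0,T)$, then every function driven by $\Lambda$ and extended by $g$ is a solution of \eqref{eq:PME}.
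\end{lemma}
\begin{proof}
Let $I$ be the set of Lebesgue points of the map $t\mapsto u(t)\in L^1_{\rm loc}(D)$. Testing the equation with products of functions of $t$ and of $x$, we obtain
\begin{equation}\label{eq:int}
u(t)-u(s)+L\int_s^tu^m\,dr=0\quad\text{in }D,\qquad s<t,\quad s,t\in I.
\end{equation}
Let $O\Subset D$ be admissible. The function $y=\int_s^tu^m\,dr+G_Ou(t)$ is nonnegative, and $Ly=u(s)$ in $O$. By Lemma~\ref{lem:Riesz},
\begin{equation}\label{eq:H}
H_O(s,t):=G_Ou(t)-G_Ou(s)+\one_O\int_s^tu^m\,dr\in\cS(O).
\end{equation}
These functions are additive with respect to adjacent time intervals. Thus, in the set $O$, the function $u(s+\cdot)$ is the solution for the datum $G_Ou(s)+H_O(s,s+\cdot)$. By Theorem~\ref{th:exist}(b), it dominates the solution $v$ in $O$ for the constant datum $G_Ou(s)$. By Lemmas~\ref{lem:giant}(a) and~\ref{lem:W}, $v\le c_0\theta$. Hence, for a.e.\ $t>s$,
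\[
G_Ou(s)=\int_0^{t-s}v^m\,dr+G_Ov(t-s)\le\int_s^tu^m\,dr+c_0\,\theta(t-s)\sup G1.
\]
By continuity, the resulting inequality holds for all $t>s$. Letting $O\uparrow D$, we get \eqref{eq:AC}.

In particular, $Gu(s)\in\cS$ for $s\in I$, so the proof of \eqref{eq:H} now works for $O=D$. By \eqref{eq:cut} and \eqref{eq:int},
\[
LH_D(s,t)=\int_s^t\!\!\int_{D^c}g(r,z)^m\nu(\cdot-z)\,dz\,dr\quad\text{in }D.
\]
By (P2), there are unique finite measures $\lambda_{s,t}$ on $\partial_MD$ such that
\[
H_D(s,t)=\int_s^t\!\!\int_{D^c}P_D(\cdot,z)g(r,z)^m\,dz\,dr+\int_{\partial_MD}M(\cdot,Q)\,\lambda_{s,t}(dQ).
\]
By uniqueness, $\lambda_{r,s}+\lambda_{s,t}=\lambda_{r,t}$. The set $\partial_MD$ is a Borel subset of a compact metric space. The extension theorem for bimeasures \cite[III.74]{DM} therefore gives a measure $\mu$ with $\mu((s,t]\times\cdot\,)=\lambda_{s,t}$ for all $s<t$ in $I$ outside a countable set. Then $H_D(s,t)=\Lambda_{(s,t]}$, which is \eqref{eq:II}. Since the measures $\lambda_{s,t}$ are determined by $u$, so is $\mu$.

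Conversely, let $u$ be driven by $\Lambda$ and equal to $g$ off $D$. By \eqref{eq:II}, the function $\one_D\int_s^tu^m\,dr$ is bounded by an element of $\cS$. If $\alpha<2$, we also have $\int\psi(x)P_D(x,z)\,dx\ge c(1+|z|)^{-d-\alpha}$. So $\int_s^tu^m\,dr\in\cL(D)$. Applying $L$ to \eqref{eq:II} and using \eqref{eq:cut}, we get the identity in \eqref{eq:int} for a.e.\ $s<t$. This implies \eqref{eq:PME}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $u$ be a solution, and let $\mu$ be given by Lemma~\ref{lem:trace}. If $u\ge\theta W$, then (II) holds. Otherwise, take $e$ from Proposition~\ref{prop:dich} and use (P2) to write $e=G\mu_0+\int M(\cdot,Q)\lambda(dQ)$. Adding $\delta_0\otimes\lambda$ to $\mu$, we obtain (I).

The two cases exclude each other. In (I), the function $\int_0^tu^m\,dr$ is finite a.e.\ in $D$. In (II) it is infinite, because $\int_0^t\theta^m\,dr=\infty$.

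In both cases $u$ is driven by $\Lambda$, so it determines $\mu$ on $(0,T)\times\partial_MD$. In case (I), letting $t\to0^+$ in \eqref{eq:I} shows that $u$ determines $G\mu_0+\Lambda_{\{0\}}$. By (P2), it determines $\mu_0$ and $\mu(\{0\}\times\cdot\,)$.

Finally, for a triple as in (I), the right-hand side of \eqref{eq:I} is a datum. By Theorem~\ref{th:exist}, exactly one function $u\ge0$ on $(0,T)\times D$ satisfies \eqref{eq:I}. For a pair as in (II), we use Proposition~\ref{prop:inf} instead. In both cases the extension of $u$ by $g$ solves \eqref{eq:PME}, by Lemma~\ref{lem:trace}.
\end{proof}

\subsection{Lipschitz sets}
Let $D$ be Lipschitz. Then the limit defining $M(x,Q)$ exists at every $Q\in\partial D$ in the Euclidean topology, and $\partial_MD=\partial D$; see \cite{B99,BKK} for $\alpha<2$ and \cite[Chapter 8]{AG} for $\alpha=2$. Put $M(x,y):=G(x,y)/\Phi(y)$ for $y\in D$. By the Harnack inequality and bounded convergence, for $\zeta\in C_c(D)$ the function
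\[
\widehat\zeta(y):=\int_DM(x,y)\zeta(x)\,dx,\qquad y\in\overline D,
\]
is the continuous extension of $G\zeta/\Phi$ to $\overline D$.

\begin{proof}[Proof of Theorem~\ref{th:Lip}]
Denote by $F(t)$ and $F_n(t)$ the right-hand sides of \eqref{eq:I} for $u$ and $u_n$. Then
\begin{equation}\label{eq:Fsigma}
\int F(t)\zeta=\int_{[0,t]\times\overline D}\widehat\zeta(y)\,\sigma(dr\,dy),\qquad\|F(t)\|=\sigma([0,t]\times\overline D),
\end{equation}
and likewise for $F_n$ and $\sigma_n$.

(a) Let $t\to0^+$ through the times at which \eqref{eq:I} holds. The measures $\Phi u(t)\,dx$ have masses at most $\|F(t)\|$, and $\int\widehat\zeta\,\Phi u(t)=\int\zeta\,Gu(t)\to\int\zeta F(0)$. So each weak limit point $\lambda$ on $\overline D$ satisfies $\int M(\cdot,y)\lambda(dy)=F(0)$. By (P1) and (P2), $\lambda=\sigma(\{0\}\times\cdot\,)$.

(b) Let $\sigma_n\to\sigma$ vaguely. By \eqref{eq:Fsigma}, $\|F_n(t)\|$ is bounded for each $t<T$, and $F_n(t)\to F(t)$ as distributions whenever $\sigma(\{t\}\times\overline D)=0$. So $u_n\to u$ by Theorem~\ref{th:exist}(c).

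Conversely, let $u_n\to u$ as in the statement, and let $t<t'<T$. By \eqref{eq:I} and \eqref{eq:AC}, for a.e.\ $s\in(t,t')$ and all $n$,
\[
F_n(t)\le F_n(s)\le\int_0^{t'}u_n^m\,dr+C\theta(t'-s).
\]
Thus $\sigma_n([0,t]\times\overline D)$ is bounded, and $(\sigma_n)$ is vaguely relatively compact. Every limit point $\sigma'$ is carried by the relatively closed set $(\{0\}\times\overline D)\cup([0,T)\times\partial D)$. By Theorem~\ref{th:main}, it is the trace of a solution of type (I) vanishing off $D$. By the implication already proved, that solution is $u$. Hence $\sigma'=\sigma$.
\end{proof}

\begin{remark}
For $\alpha<2$, one can replace $\Phi$ in Theorem~\ref{th:Lip} by the first Dirichlet eigenfunction $\varphi_1$, the weight used in \cite{BV16}. Indeed, by \cite[Lemma 3.1]{ABR}, for bounded $f$, $x_0\in D$, and $Q\in\partial D$, the limit of $Gf(y)/G(x_0,y)$ as $y\to Q$ exists and can be taken under the integral sign. We apply this to $\varphi_1=G(\lambda_1\varphi_1)$ and $\Phi=G\psi$. It follows that $\varphi_1/\Phi$ extends to a positive continuous function on $\overline D$. The change of weight only multiplies the traces by this function.
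\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:DK}]
Assume (ii). If $u$ is of type (I), then $u\le\theta W$ by Lemma~\ref{lem:giant}(a). If $u$ is of type (II), then $u=\theta W$ by Proposition~\ref{prop:inf}. Thus (ii) implies (iii). Next, $W^m\le CG1$, and $G1$ tends to $0$ at the boundary of a Lipschitz set. So (iii) implies (i).

Assume (i). Let $s<t$ be as in \eqref{eq:II}, and let $h:=\Lambda_{(s,t]}$. Since $g=0$, we have $Lh=0$ in $D$, and $h$ is locally bounded in $D$. Let $\eps>0$. By (i) and \eqref{eq:II}, $h\le Gu(t)+\eps$ near $\partial D$. Hence $h\le Gf+\eps\one_D$, where $f=u(t)+C\psi$ and $C$ is large. The function $y=Gf+\eps\one_D-h$ is nonnegative, and $Ly\ge f$ in $D$. By Lemma~\ref{lem:Riesz}, $y\ge Gf$, that is, $h\le\eps$. Therefore $h=0$, which gives (ii).

The last assertion now follows from Theorems~\ref{th:main} and~\ref{th:Lip}(a).
\end{proof}

\appendix
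\section{The resolvent equation}\label{app}

Let $\cE(v,\zeta)=\int\nabla v\cdot\nabla\zeta$ if $\alpha=2$, and otherwise
\[
\cE(v,\zeta)=\frac12\int_{\Rd}\int_{\Rd}(v(x)-v(y))(\zeta(x)-\zeta(y))\,\nu(x-y)\,dx\,dy.
\]
Let $\mathcal H\subset L^2(D)$ be the completion of $C_c^\infty(D)$ with respect to $\cE$. For $f\in L^2(D)$, the function $Gf$ is the unique element of $\mathcal H$ such that $\cE(Gf,\zeta)=\int f\zeta$ for all $\zeta\in\mathcal H$. The space $\mathcal H$ is stable under composition with Lipschitz functions vanishing at $0$, its bounded elements form an algebra, and $\cE(v,v^+)\ge0$ for $v\in\mathcal H$; see \cite{FOT}.

\begin{proof}[Proof of Lemma~\ref{lem:res}]
Let $v\in\mathcal H$ minimize the strictly convex, coercive functional
\[
\frac\tau2\,\cE(v,v)+\int_D\Big(\frac m{m+1}|v|^{1+1/m}-fv\Big),
\]
and put $R_\tau f:=u:=|v|^{1/m}\operatorname{sgn}v\in L^2(D)$. Then
\begin{equation}\label{eq:EL}
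\tau\,\cE(v,\zeta)=\int_D(f-u)\zeta,\qquad\zeta\in\mathcal H,
\end{equation}
that is, $Gu+\tau v=Gf$. Let $v',u'$ correspond to $f'\ge f$. Testing the difference of the equations with $(v-v')^+$, we get $\int(u-u')(v-v')^+\le0$, so $u\le u'$. Since $R_\tau0=0$, it follows that $u\ge0$ and $v=u^m$.

Let $\beta(a):=a\wedge k$ and $B(a):=\int_0^a\beta$ for $a\ge0$, and let $z:=\beta(v)$. We take $\zeta=\Phi z$ in \eqref{eq:EL}. Since $z=\Psi_k'(u)$ and $\Psi_k$ is convex,
\begin{equation}\label{eq:ent}
\tau\,\cE(v,\Phi z)\le\int_D\big(\Psi_k(f)-\Psi_k(u)\big)\Phi.
\end{equation}
Note that $\cE(B(v),\Phi)=\int B(v)\psi\ge0$. If $\alpha=2$, then
\[
\cE(v,\Phi z)=\cE(B(v),\Phi)+\int_D\Phi|\nabla z|^2\ge c(K)\,r^{-2}\,\Gamma_{K,r}(z),
\]
because $\Phi$ is bounded below on the $r_K$-neighborhood of $K$.

Let $\alpha<2$. Since $0\le\beta'\le1$, for $a,b\ge0$ we have
\[
\Theta(a,b):=B(b)-B(a)-\beta(a)(b-a)=\int_a^b(\beta(s)-\beta(a))\,ds\ge\tfrac12(\beta(b)-\beta(a))^2.
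\]
With $a=v(x)$ and $b=v(y)$, a direct computation gives
\[
(a-b)\big(\Phi(x)\beta(a)-\Phi(y)\beta(b)\big)=\big(B(a)-B(b)\big)\big(\Phi(x)-\Phi(y)\big)+\Phi(x)\Theta(a,b)+\Phi(y)\Theta(b,a).
\]
We integrate this against $\frac12\nu(x-y)\,dx\,dy$ and use $\chi_r\le Cr^\alpha\nu$ to obtain
\[
\cE(v,\Phi z)\ge\cE(B(v),\Phi)+\frac12\int_{\Rd}\int_{\Rd}\Phi(x)(z(x)-z(y))^2\nu(x-y)\,dx\,dy\ge c(K)\,r^{-\alpha}\,\Gamma_{K,r}(z).
\]
In both cases, the estimate of the lemma follows from \eqref{eq:ent}.
\end{proof}

\end{document}
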